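\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maindef}[mainthm]{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\lcm}{lcm}

\title[The size of the twists in the converse theorem]{The size of the twists in the converse theorem for finite general linear groups}
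\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The finite field analogue of Jacquet's conjecture, proved by Nien, recovers a cuspidal representation of $\GL_n(\F_q)$ from its central character and its gamma factors against $\GL_m(\F_q)$ for $m\le n/2$. We show that the rank really needed in the worst case is $(\log n)^{1/2+o(1)}$. For every $q$, twists of rank $O\big((\log n)^{1/2}(\log\log n)^{3/2}\big)$ separate all complex cuspidal representations. If $q$ is not prime, twists of rank at most $(\log_q n)^{1/2}$ fail to do so for infinitely many $n$. For prime $q$ we prove a lower bound of the same order under the generalized Riemann hypothesis. For each $n$ and $q$, the results carry over to characteristic $\ell$ for all but finitely many $\ell$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $q=p^f$ be a power of a prime $p$, put $G_n=\GL_n(\F_q)$, and fix a nontrivial character $\psi:\F_q\to\C^\times$. Representations are irreducible and, unless stated otherwise, complex. To a cuspidal representation $\pi$ of $G_n$ and a generic representation $\pi'$ of $G_m$ with $m<n$, the Rankin--Selberg method attaches a number $\gamma(\pi\times\pi',\psi)\in\C^\times$. A converse theorem says that some collection of these numbers determines $\pi$. The basic question is how large $m$ has to be.

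\begin{maindef}
For $n\ge2$, the \emph{twisting rank} $\tw(n,q)=\tw(n,q,\psi)$ is the least $M\geq 1$ with the following property. If $\pi_1,\pi_2$ are cuspidal representations of $G_n$ and
\[
\gamma(\pi_1\times\pi',\psi)=\gamma(\pi_2\times\pi',\psi)
\]
for all generic representations $\pi'$ of $G_m$ with $1\le m\le M$, then $\pi_1\cong\pi_2$.
\end{maindef}

Roditty \cite{Rod} proved converse theorems with twists of rank at most $n-1$ and $n-2$. Bakeberg, Gerbelli-Gauthier, Goodson, Iyengar, Moss and Zhang \cite{BGGIMZ} proved that $\tw(n,q)\le n-1$ in every characteristic other than $p$, once the gamma factors are allowed nilpotent coefficients, and asked whether the rank can be lowered to $\lfloor n/2\rfloor$. Over $\C$, and for representations with the same central character, that bound is a theorem of Nien \cite{Nien}. Its $p$-adic counterpart is Jacquet's conjecture, proved in \cite{Chai,JL} and shown to be sharp for prime $n$ in \cite{ALST}. Over finite fields, twists by characters are enough when $q=p$ and $n\le5$, by Nien and Zhang \cite{NZ}, and when $n<\frac{q-1}{2\sqrt q}+1$, by Yun's appendix to their paper. They are not enough for $\GL_6(\F_3)$ \cite{NZ}. For fixed $q$ and growing $n$, the bounds in these works are linear in $n$.

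Our main result is the following.

\begin{mainthm}\label{thm:main}
There is an absolute constant $C$ such that, for all $n\ge2$, $q$ and $\psi$,
\[
\tw(n,q)\le C\,L^{1/2}(\log L)^{3/2},\qquad\text{where } L=2+\log_p n .
\]
\end{mainthm}

An argument that uses square-root cancellation over $\F_{q^m}$, as Yun's does over $\F_q$, needs $q^m$ to exceed a power of $n$, and so stops at $m$ of order $\log n$. In Theorem~\ref{thm:main}, for fixed $q$, the fields $\F_{q^m}$ have only $n^{o(1)}$ elements. Thus about $q^n/n$ representations are separated by $n^{o(1)}$ gamma factors. The exponent $1/2$ cannot be lowered.

\begin{mainthm}\label{thm:lower}\leavevmode
\begin{enumerate}
\item Suppose that $q$ is not prime and that $\psi$ factors through $\Tr_{\F_q/\F_p}$. Then $\tw(n,q)>(\log_q n)^{1/2}$ for infinitely many $n$.
\item Suppose that $q=p$, and assume the Riemann hypothesis for Dedekind zeta functions (GRH). There is $c_p>0$ such that $\tw(n,p)>c_p(\log n)^{1/2}$ for infinitely many $n$. This remains true if one considers only representations with trivial central character.
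\end{enumerate}
\end{mainthm}

The two representations constructed for part (1) have different central characters. Part (2) shows, conditionally, that fixing the central character does not help. The representations that need twists of large rank are rare. Recall that a prime $s$ is a \emph{primitive divisor} of $q^n-1$ if $q$ has order $n$ modulo $s$.

\begin{mainthm}\label{thm:typical}
Let $m<n$ and $q^m>49$. Let $\pi$ be the cuspidal representation of $G_n$ attached to a character of $\F_{q^n}^\times$ whose order is divisible by a power $s^v>2n+1$ of a primitive divisor $s$ of $q^n-1$. Then the twists of rank dividing $m$ distinguish $\pi$ from every other cuspidal representation of $G_n$. For $n\ge3$, the hypothesis on $\pi$ fails for a proportion $O(n^3q^{-\varphi(n)})$ of the cuspidal representations.
\end{mainthm}

For $q>49$ one may take $m=1$, which addresses \cite[Question~1.3]{NZ} in every degree. The closest earlier results are those of Adrian, Diamond, Kramer and Tam \cite{ADKT}. They show, for instance, that a character of maximal order is determined by its Gauss sum up to the Frobenius of $\F_p$.

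The proof of Theorem~\ref{thm:main} begins, as in \cite{NZ}, by writing gamma factors as products of Gauss sums and applying Stickelberger's theorem. We then use the non-vanishing of $L(1,\chi)$, which is the classical tool for studying multiplicative relations among Gauss sums \cite{Yam,KR}. Two further steps are needed. First, we attach to any two distinct cuspidal representations a set of at most sixteen integers of size $O(n^2)$. If the gamma factors agree in ranks dividing $m$, then either these integers share a large factor with $q^m-1$, or two of them differ by a factor $\pm p^j$ modulo $q^m-1$. Second, we show that such congruences cannot hold for many $m$ at once. Since $j$ varies with $m$, the Chinese remainder theorem does not give this. We use an interpolation determinant, a device from transcendence theory due to Laurent \cite{Lau}. The two alternatives correspond to the two parts of Theorem~\ref{thm:lower}, which are proved in the appendices.

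\subsection{Future directions}

\subsubsection{Uniformity in $\ell$}
Corollary~\ref{cor:modl} transfers our results to the gamma factors of \cite{BGGIMZ} for all $\ell$ outside a finite set depending on $n$ and $q$. We prove nothing for the remaining primes, which include those dividing $\#G_n$. Our method uses $p$-adic valuations, and these are lost on reduction modulo $\ell$.

\subsubsection{The exact order}
We do not know whether the factor $(\log L)^{3/2}$ in Theorem~\ref{thm:main} can be removed, or whether Theorem~\ref{thm:lower}(2) can be proved without GRH.

\section{Preliminaries}

We write $\ee(y)=e^{2\pi iy}$, $\langle y\rangle$ for the fractional part of $y$, and $v_r$ for the $r$-adic valuation. Implied constants are absolute unless a subscript indicates otherwise.

\subsection{Cuspidal representations}
Let $\cX=\Z_{(p)}/\Z$, and let $\cX[N]$ be its $N$-torsion. For $a\in\cX$, let $O_a$ be the orbit of $a$ under multiplication by $q$. We call $\#O_a$ the \emph{degree} of $a$. Fix a place of $\overline\Q\subset\C$ above $p$, and let $\omega:\overline\F_q^\times\to\overline\Q^\times$ be the associated Teichm\"uller character.

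If $a$ has degree $n$, then $\omega^{(q^n-1)a}$ is a regular character of $\F_{q^n}^\times$, of the same order as $a$. Let $\pi_a$ be the cuspidal representation of $G_n$ attached to it by Green \cite{Gre}. The map $O_a\mapsto\pi_a$ is a bijection from orbits of size $n$ to cuspidal representations of $G_n$. The central character of $\pi_a$ is $\pi_z$, where $z=\sum_{x\in O_a}x$.

\subsection{Gauss sums}
For $x\in\cX[q^k-1]$, let $\chi_{x,k}$ be the character $\omega^{-(q^k-1)x}$ of $\F_{q^k}^\times$, and put
\[
g_k(x)=-\sum_{y\in\F_{q^k}^\times}\chi_{x,k}(y)\,\psi(\Tr_{\F_{q^k}/\F_q}y).
\]
Then $g_k(qx)=g_k(x)$. If $\psi$ factors through $\Tr_{\F_q/\F_p}$, then also $g_k(px)=g_k(x)$. Stickelberger's theorem \cite[\S6.2]{Was} gives
\begin{equation}\label{eq:stick}
v_p(g_k(x))=\sum_{i=0}^{fk-1}\langle p^ix\rangle .
\end{equation}
For $a,t\in\cX$ of degrees $n,m$, put
\[
G(a,t)=\prod_{i=0}^{\gcd(n,m)-1}g_{\lcm(n,m)}(a+q^it).
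\]
This product has one factor for each orbit of $q$ on $O_a\times O_t$.

\subsection{Gamma factors}
The gamma factor is defined by the Rankin--Selberg functional equation; see \cite{Rod,Nien,BGGIMZ}. We use it only through the following formula. For cuspidal $\pi'$ it is due to Ye and Zelingher \cite[\S4]{YZ}, and the general case follows from the multiplicativity theorem of Soudry and Zelingher \cite{SZ}.

\begin{theorem}[\cite{YZ,SZ}]\label{thm:formula}
Let $a$ have degree $n$. Let $\pi'$ be a generic representation of $G_m$, $m<n$, with cuspidal support $\pi_{t_1},\dots,\pi_{t_s}$. Then
\[
\gamma(\pi_a\times\pi',\psi)=\pm q^{j/2}\prod_{i=1}^sG(a,t_i).
\]
The integer $j$ depends only on $n$ and $\pi'$. The sign depends only on $n$, $\pi'$ and the value at $-1$ of the central character of $\pi_a$.
\end{theorem}

\section{From gamma factors to congruences}\label{sec:cong}

In this section we fix $a,b\in\cX$ of degree $n\ge2$ with $O_a\ne O_b$. Write $a=j_a/N_a$ and $b=j_b/N_b$ in lowest terms, so that $N_a$ and $N_b$ divide $q^n-1$. For $m<n$, we say that $a$ and $b$ \emph{agree at level $m$} if
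\[
\gamma(\pi_a\times\pi_t,\psi)=\gamma(\pi_b\times\pi_t,\psi)\qquad\text{for all } t\in\cX[q^m-1].
\]
These $\pi_t$ are the cuspidal representations of rank dividing $m$.

\subsection{The integers attached to a Dirichlet character}
Let $\Xi$ be the set of primitive Dirichlet characters $\xi$ that have conductor dividing $q^n-1$ and satisfy $\xi(q)=1$. For $\xi\in\Xi$ of conductor $\ff$, $x\in\{a,b\}$ and $d\ge1$, define
\[
c_x^\xi(d)=\frac{\xi(j_x)\,\mu(w)\,\overline\xi(w)}{\varphi(N_x)}\qquad\text{if } w=\frac{N_x}{\ff d}\text{ is an integer},
\]
and $c^\xi_x(d)=0$ otherwise. Here $\mu$ is the M\"obius function. If $\ff\nmid N_x$, then $c_x^\xi=0$. If $\ff\mid N_x$, the support of $c_x^\xi$ has $2^k$ elements, where $k$ is the number of primes dividing $N_x$ but not $\ff$. Its largest element is then $N_x/\ff$, where the value is $\xi(j_x)/\varphi(N_x)$.

Put $c^\xi=c_a^\xi-c_b^\xi$, and let $\cD(\xi)$ be the support of $c^\xi$. Its elements are prime to $p$. The section has two results.

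\begin{proposition}\label{prop:dichotomy}
Let $\xi\in\Xi$ with $\cD(\xi)\ne\emptyset$. If $a$ and $b$ agree at level $m$, then at least one of the following holds.
\begin{enumerate}
\item[(i)] $\gcd(d,q^m-1)\ge q^{m/2}-1$ for every $d\in\cD(\xi)$.
\item[(ii)] There are distinct $d,d'\in\cD(\xi)$ and $j\ge0$ with $d'\equiv\pm p^jd\pmod{q^m-1}$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:choice}
There is $\xi\in\Xi$ such that $\cD(\xi)$ is a nonempty set of at most $16$ integers, each at most $15n^2$.
\end{proposition}

Both rest on the following computation. Let $\sigma=1_{O_a}-1_{O_b}$, and put
\[
\widehat\sigma(k)=\sum_{x\in\cX}\sigma(x)\ee(kx),\qquad
\widehat\sigma_\xi(k)=\frac1{\varphi(\Lambda)}\sum_{u\in(\Z/\Lambda)^\times}\overline\xi(u)\,\widehat\sigma(uk).
\]
Here $\Lambda$ is any multiple of $q^n-1$; the result does not depend on the choice.

\begin{lemma}\label{lem:fourier}
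Let $\xi\in\Xi$, and let $\tau(\overline\xi)\ne0$ be the classical Gauss sum. For $k\ge1$,
\[
\widehat\sigma_\xi(k)=n\,\tau(\overline\xi)\sum_{d\mid k}c^\xi(d)\,d\,\xi(k/d).
\]
Moreover, $\cD(\xi)\ne\emptyset$ for some $\xi\in\Xi$.
\end{lemma}

\begin{proof}
Since $\xi(q)=1$, the $n$ elements of $O_a$ contribute equally to $\widehat\sigma_\xi(k)$. Write $N=N_a$. The contribution of $a$ is zero unless $\ff\mid N$. In that case it is $\xi(j_a)/\varphi(N)$ times
\[
\sum_{u\in(\Z/N)^\times}\overline\xi(u)\,\ee\Big(\frac{uk}N\Big)
=\sum_{wd=N/\ff}\mu(w)\overline\xi(w)\sum_{u\bmod \ff d}\overline\xi(u)\,\ee\Big(\frac{uk}{\ff d}\Big),
\]
where the equality is M\"obius inversion. The inner sum is $d\,\tau(\overline\xi)\,\xi(k/d)$ if $d\mid k$, and is zero otherwise. The same holds for $b$, which proves the formula.

The periodic function $\widehat\sigma$ is nonzero and invariant under $k\mapsto qk$. It is therefore the sum of the $\widehat\sigma_\xi$ over $\xi\in\Xi$, and one of these is nonzero.
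\end{proof}

\subsection{Proof of the dichotomy}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
Put $Q=q^m-1$ and $\Lambda=(q^n-1)Q$. By Theorem~\ref{thm:formula}, $G(a,t)=\pm G(b,t)$ for all $t\in\cX[Q]$. For $u\in(\Z/\Lambda)^\times$, apply the automorphism of $\Q(\zeta_p,\zeta_\Lambda)$ that fixes $\zeta_p$ and raises $\zeta_\Lambda$ to the power $u$. This gives $G(ua,ut)=\pm G(ub,ut)$. By \eqref{eq:stick},
\[
v_p(G(ua,ut))=\sum_{x\in O_a}\sum_{y\in O_t}\sum_{i=0}^{f-1}\langle up^i(x+y)\rangle
=\frac{\#O_t}{m}\sum_{x\in O_a}\sum_{i=0}^{fm-1}\langle up^i(x+t)\rangle .
\]
Hence
\begin{equation}\label{eq:frac}
\sum_{i=0}^{fm-1}\sum_{x}\sigma(x)\langle up^i(x+t)\rangle=0 .
\end{equation}

For a periodic function $F$ on $\Z$, let $S(F)=\sum_{k\ge1}(F(k)-F(-k))/k$. If $F(k)=\ee(ky)$ with $0\ne y\in\Q/\Z$, then $S(F)=2\pi i(\frac12-\langle y\rangle)$. We have $\sum_x\sigma(x)=0$, and $x+t\ne0$ whenever $\sigma(x)\neq0$, because $m<n$. So \eqref{eq:frac} says that
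\begin{equation}\label{eq:S}
\sum_{i=0}^{fm-1}S\big(k\mapsto(\widehat\sigma h)(up^ik)\big)=0
\end{equation}
for $h(k)=\ee(kt)$. By linearity, \eqref{eq:S} holds for every function $h$ on $\Z/Q$.

Suppose that (i) fails. Let $\delta$ be the least value of $\gcd(d,Q)$ for $d\in\cD(\xi)$, and put $Q'=Q/\delta$. Then $Q'>q^{m/2}+1$. It follows that for $|j|\le fm/2$, the congruence $\pm p^j\equiv1\pmod{Q'}$ holds only with the plus sign and $j=0$. So the subgroup $\Gamma$ of $(\Z/Q')^\times$ generated by $-1$ and $p$ is the direct product of cyclic groups of orders $2$ and $fm$. Since $\xi(p)^f=1$, there is a character $\eta_0$ of $\Gamma$ with
\[
\eta_0(-1)=-\xi(-1),\qquad \eta_0(p)=\overline\xi(p).
\]

Let $\eta$ be any Dirichlet character modulo $Q'$ extending $\eta_0$. Then $\xi\eta$ is odd and $\xi\eta(p)=1$. Define $h(k)=\eta(k/\delta)$ if $\delta\mid k$, and $h(k)=0$ otherwise. This function has period $Q$, is supported on the $k$ with $\gcd(k,Q)=\delta$, and satisfies $h(uk)=\eta(u)h(k)$ for $u$ prime to $\Lambda$. Multiply \eqref{eq:S} by $\overline{\xi\eta}(u)$ and average over $u$. The result is $fm\,S(\widehat\sigma_\xi h)=0$. As $\widehat\sigma_\xi h$ is odd, Lemma~\ref{lem:fourier} gives
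\[
\sum_{d\in\cD(\xi)}c^\xi(d)\sum_{k\ge1}\frac{h(dk)\xi(k)}k=0 .
\]
If $h(dk)\ne0$, then $\gcd(d,Q)$ divides $\delta$, and so equals $\delta$ by minimality. For such $d$ we have $h(dk)=\eta(d/\delta)\eta(k)$ for all $k$. Therefore
\[
L(1,\xi\eta)\sum_{\gcd(d,Q)=\delta}c^\xi(d)\,\eta(d/\delta)=0 .
\]
The character $\xi\eta$ is odd, so it is not principal and $L(1,\xi\eta)\ne0$. The finite sum thus vanishes for every extension $\eta$ of $\eta_0$.

Fix $d_0\in\cD(\xi)$ with $\gcd(d_0,Q)=\delta$. Multiply the finite sum by $\overline\eta(d_0/\delta)$ and average over $\eta$. Only the terms with $d/\delta\in(d_0/\delta)\Gamma$ survive. The term $d=d_0$ is nonzero, so there is another one. It satisfies $d\equiv\pm p^jd_0\pmod Q$ for some $j$, which is (ii).
\end{proof}

\subsection{Choice of the character}

\begin{proof}[Proof of Proposition~\ref{prop:choice}]
Among the $\xi\in\Xi$ with $c^\xi\ne0$, choose one whose conductor $\ff$ is largest. It suffices to show the following for each $N\in\{N_a,N_b\}$ divisible by $\ff$: we have $N/\ff\le15n^2$, and at most three primes divide $N$ but not $\ff$. By symmetry, take $N=N_a$.

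Call a character $\theta$ of $(\Z/N)^\times$ \emph{raising} if $\theta(q)=1$ and $\xi\theta$ has conductor greater than $\ff$. We claim that
\begin{equation}\label{eq:productfree}
\text{the product of two raising characters is never raising.}
\end{equation}
Let $\theta$ be raising, and let $\xi'\in\Xi$ be the primitive character inducing $\xi\theta$. By maximality $c_a^{\xi'}=c_b^{\xi'}$, and this function is nonzero because the conductor of $\xi'$ divides $N$. Comparing the largest elements of the two supports, and the values there, gives $N_b=N$ and $\xi'(j_a)=\xi'(j_b)$. Put $u=j_b/j_a\in(\Z/N)^\times$. Since $N_a=N_b$ and $c^\xi\ne0$, we have $\xi(u)\ne1$. So every raising character takes the same value $\overline\xi(u)\ne1$ at $u$, which proves \eqref{eq:productfree}.

Write $N=\ff DN_1$, where $N_1$ is the largest divisor of $N$ prime to $\ff$. Every nontrivial character of $(\Z/N_1)^\times/\langle q\rangle$ is raising. A group with at least three elements contains two nontrivial elements with nontrivial product. So by \eqref{eq:productfree}, the cyclic group $\langle q\rangle$ has index at most $2$ in $(\Z/N_1)^\times$. Hence $\varphi(N_1)\le2n$, and $N_1$ has at most two odd prime factors. In particular
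\[
N_1\le 2\cdot\tfrac32\cdot\tfrac54\,\varphi(N_1)\le\tfrac{15}2n .
\]

It remains to show that $D\mid 2n$. If not, there is a prime $r\mid\ff$ such that $v=v_r(N)$ satisfies $v-v_r(2n)>v_r(\ff)$. Since $\ff$ is a conductor, $v_r(\ff)\ge2$ if $r=2$. So $v-v_r(2n)$ is at least $2$, and at least $3$ if $r=2$. Let $\lambda$ be a character of conductor $r^v$. Then $\lambda^n$ and $\lambda^{2n}$ have conductors $r^{v-v_r(n)}$ and $r^{v-v_r(2n)}$. They are trivial on $q$, because $q^n\equiv1\pmod N$. So both are raising, contrary to \eqref{eq:productfree}.
\end{proof}

\section{Powers of \texorpdfstring{$p$}{p} modulo \texorpdfstring{$p^m-1$}{p\^{}m-1}}

By a theorem of Schinzel \cite{Sch}, a rational number that is a power of $p$ modulo almost all primes is a power of $p$. See \cite{BLSW} for quantitative versions with prime moduli. We need such a statement for the moduli $p^m-1$. For a number of height $p^L$, comparing sizes for one modulus at a time excludes only those $m$ that are at least of order $L$. The next result uses many moduli together.

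\begin{theorem}\label{thm:dioph}
Let $L\ge2$, and let $u,v\le p^L$ be distinct positive integers prime to $p$. Let $\cM$ be a finite set of odd primes. Suppose that for each $m\in\cM$ there is $j_m\ge0$ with
\[
u\equiv p^{j_m}v\pmod{p^m-1}.
\]
Then $\sum_{m\in\cM}m\ll L(\log L)^2$.
\end{theorem}

\subsection{A zero estimate}
A polynomial has \emph{bidegree at most} $(A,B)$ if its degrees in $X$ and $Y$ are at most $A$ and $B$. The comparison of $g(X,Y)$ with $g(X^2,Y^2)$ below is borrowed from the study of torsion points on curves \cite{BS}.

\begin{lemma}\label{lem:zero}
Let $Z\subset(\C^\times)^2$ be a finite set of points of odd order, and let $x,y$ be multiplicatively independent positive rational numbers. Suppose that a nonzero $F\in\Q[X,Y]$ of bidegree at most $(A_0,B_0)$ vanishes on $Z$. Then some $F^*\in\Q[X,Y]$ of bidegree at most $(3A_0,2B_0)$ vanishes on $Z$ but not at $(x,y)$.
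\end{lemma}

\begin{proof}
Bidegrees add under multiplication. So we may treat each irreducible factor of $F$ separately, together with the points of $Z$ at which it vanishes. Thus assume that $F=g$ is irreducible over $\Q$, with bidegree exactly $(A_0,B_0)$. If $g(x,y)\ne0$, take $F^*=g$. Suppose that $g(x,y)=0$, and note that $y$ is not a root of unity. If $A_0=0$, then $g$ is a multiple of $Y-y$, so $Z$ is empty and we take $F^*=1$. Suppose that $A_0\ge1$.

Let $h=g(X^2,Y^2)$. A point of odd order is Galois conjugate to its square, so $h$ vanishes on $Z$. If $g$ divided $h$, then $g(x^{2^k},y^{2^k})$ would vanish for all $k$. This is impossible: the positive numbers $x^iy^j$ are distinct, so one monomial of $g$ dominates as $k\to\infty$. Thus $g$ and $h$ are coprime.

Let $V$ be the $\Q$-vector space of polynomials of bidegree at most $(3A_0-1,2B_0)$ that vanish on $Z$. To a list of $3A_0$ elements of $V$, attach the determinant in $\Q[Y]$ of their coefficients with respect to $X$. For the list
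\[
X^ig\quad(0\le i<2A_0),\qquad X^ih\quad(0\le i<A_0),
\]
this is the resultant of $g$ and $h$ up to sign, so it is nonzero. Choose a list whose determinant is nonzero and vanishes to the least possible order at $Y=y$.

If that order were positive, a nontrivial $\Q$-linear combination of the list would be divisible by $Y-y$. The quotient would lie in $V$, since $Y-y$ has no zero on $Z$. Substituting it for a member that occurs in the combination would lower the order. So the determinant does not vanish at $y$. The specializations of the list at $Y=y$ therefore span all polynomials in $X$ of degree less than $3A_0$, and one of them is nonzero at $x$.
\end{proof}

\subsection{The interpolation determinant}

\begin{proof}[Proof of Theorem~\ref{thm:dioph}]
Put $z=\sum_{m\in\cM}m$. We may assume that $z\ge L$ and that $z$ exceeds a large absolute constant. Set
\[
T=\lceil3\log_2z\rceil,\quad A_0=\lfloor\sqrt{z/L}\rfloor,\quad B_0=\lfloor\sqrt{zL}\rfloor,\quad A=3A_0,\quad B=2B_0+T .
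\]
Then $T\le\sqrt z$, $(A+1)(B+1)\le z^2$ and $AL+B\le6\sqrt{zL}$.

We consider two kinds of linear forms on polynomials $F$ of bidegree at most $(A,B)$, written as row vectors in the monomial basis.
\begin{itemize}
\item For each $m\in\cM$, take the $m$ coefficients of the remainder of $F(Y^{j_m},Y)$ modulo $Y^m-1$. This gives $z$ \emph{torsion rows}, with entries in $\{0,1\}$. They all kill $F$ exactly when $F$ vanishes on
\[
Z=\{(\zeta^{j_m},\zeta): m\in\cM,\ \zeta^m=1\}.
\]
\item For $1\le t\le T$, take $E_t(F)=v^{tA}F\big((u/v)^t,p^t\big)$. Its entries are integers of size at most $p^{t(AL+B)}$.
\end{itemize}

Since $(A_0+1)(B_0+1)>z$, some nonzero rational polynomial of bidegree at most $(A_0,B_0)$ vanishes on $Z$. The numbers $u/v$ and $p$ are multiplicatively independent. Apply Lemma~\ref{lem:zero} at the point $((u/v)^t,p^t)$, and multiply the result by $\prod_{t'\ne t}(Y-p^{t'})$. We obtain a polynomial of bidegree at most $(A,B)$ that is killed by every row except $E_t$. So a maximal independent set of torsion rows, together with $E_1,\dots,E_T$, is linearly independent. Let $\Delta$ be a nonzero maximal minor of the integer matrix with these rows.

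For $m\in\cM$, the hypothesis gives
\[
E_t(F)\equiv v^{tA}F(p^{tj_m},p^t)\pmod{p^m-1}\qquad\text{for all } F \text{ with integer coefficients}.
\]
As $(p^t)^m\equiv1\pmod{p^m-1}$, we can write $E_t=R_t+(p^m-1)E_t'$, where $R_t$ is a linear combination of torsion rows and $E'_t$ has integer entries. The row $R_t$ lies in the $\Q$-span of the chosen torsion rows, so subtracting it does not change $\Delta$. Hence $(p^m-1)^T$ divides $\Delta$. The numbers $(p^m-1)/(p-1)$ are pairwise coprime, and each is at least $p^{2m/3}$. Thus
\[
|\Delta|\ge p^{2Tz/3}.
\]
On the other hand, Hadamard's inequality and $z\le p^{T/3}$ give
\[
|\Delta|\le z^{z+T}p^{T^2(AL+B)}\le p^{T(z+T)/3+6T^2\sqrt{zL}} .
\]
Comparing exponents, $z\le T+18T\sqrt{zL}$. So $z\ll L(\log z)^2$, and therefore $z\ll L(\log L)^2$.
\end{proof}

\section{Converse theorem}

\subsection{All cuspidal representations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
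Let $M=\tw(n,q)-1$, so that $M<n$. We may assume $M\ge3$. By definition there are $a,b$ of degree $n$, with $O_a\ne O_b$, that agree at every level $m\le M$. Choose $\xi$ as in Proposition~\ref{prop:choice}. Each odd prime $m\le M$ satisfies (i) or (ii) of Proposition~\ref{prop:dichotomy}.

Fix $d\in\cD(\xi)$. If $m$ satisfies (i), then
\[
\gcd\Big(d,\frac{q^m-1}{q-1}\Big)\ge\frac{q^{m/2}-1}{q-1}\ge q^{m/2-1}\ge p^{m/6}.
\]
These divisors of $d$ are pairwise coprime as $m$ varies. So the sum of all such $m$ is at most $6\log_p(15n^2)\le12L$.

If $m$ satisfies (ii), then $d'^2\equiv p^{2j}d^2\pmod{p^m-1}$ for one of at most $240$ ordered pairs $(d,d')$ of distinct elements of $\cD(\xi)$. Here $d^2,d'^2\le225n^4\le p^{4L}$. By Theorem~\ref{thm:dioph}, applied to each pair, the sum of all such $m$ is $O(L(\log L)^2)$.

By Chebyshev's bound,
\[
\frac{M^2}{\log M}\ll\sum_{\substack{3\le m\le M\\ m\text{ prime}}}m\ll L(\log L)^2 .
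\]
Hence $\log M\ll\log L$, and then $M\ll L^{1/2}(\log L)^{3/2}$.
\end{proof}

\subsection{Almost all cuspidal representations}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Let $\pi=\pi_a$, and let $b$ be as in Section~\ref{sec:cong}. We may take $s^v$ to be the exact power of $s$ dividing $N_a$. It suffices to find $\xi\in\Xi$ with
\begin{equation}\label{eq:six}
\emptyset\ne\cD(\xi)\subset\{1,\dots,6\}.
\end{equation}
Indeed, (i) of Proposition~\ref{prop:dichotomy} then fails because $q^{m/2}>7$. In (ii) we may assume $0\le j\le fm/2$, after exchanging $d$ and $d'$ if necessary. Then $|d'\mp p^jd|\le6(q^{m/2}+1)<q^m-1$, so $d'=p^jd$. This is impossible for distinct integers prime to $p$. So $a$ and $b$ do not agree at level $m$.

For each $n$-th root of unity $\zeta$, the characters $\kappa$ modulo $s^v$ with $\kappa(q)=\zeta$ form a coset $K_\zeta$ of size $\varphi(s^v)/n$. At most a third of them are imprimitive. For $v=1$ this holds because $(s-1)/n\ge3$, and for $v\ge2$ because $s\ge3$. In particular, every character modulo $N_a/s^v$ can be multiplied by a primitive character modulo $s^v$ so as to become trivial on $q$. Write $N^\flat=N/2$ if $N\equiv2\pmod4$, and $N^\flat=N$ otherwise. It follows that some $\xi\in\Xi$ has conductor $N_a^\flat$.

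\smallskip\noindent\textbf{Case 1:} $N_a\ne N_b$. If $N_a^\flat\nmid N_b$, this $\xi$ satisfies \eqref{eq:six}. Otherwise $s^v\mid N_b$, so we may exchange $a$ and $b$, and we are done unless $N_a^\flat=N_b^\flat$. In that case $\{N_a,N_b\}=\{\ff,2\ff\}$ and $2\in\cD(\xi)\subset\{1,2\}$.

\smallskip\noindent\textbf{Case 2:} $N_a=N_b=N$. Write $b=ua$, with $u\notin\langle q\rangle$ in $(\Z/N)^\times$. We need $\xi\in\Xi$ with $\xi(u)\ne1$ whose conductor satisfies $\ff\mid N$ and $N/\ff\le6$.

Suppose that $u$ is not a power of $q$ modulo $s^v$. Fix $\xi_0$ of conductor $(N/s^v)^\flat$, and put $\zeta=\overline{\xi_0}(q)$. At most half of the $\kappa\in K_\zeta$ satisfy $\xi_0\kappa(u)=1$. So $\xi=\xi_0\kappa$ works for some primitive $\kappa$.

Otherwise, after moving $b$ in its orbit, we have $u\equiv1\pmod{s^v}$, and $u\not\equiv1\pmod{r^k}$ for some other prime power $r^k$ exactly dividing $N$. We construct a character $\xi_0$ modulo $N/s^v$. At the primes other than $r$, choose components of the largest possible conductor. At least half of the choices at $r$ then give $\xi_0(u)\ne1$. If $r$ is odd and $r^k\ne3$, fewer than half of the characters modulo $r^k$ are imprimitive, so we can arrange that $\xi_0$ has conductor at least $N/(2s^v)$. If $r^k=3$, the conductor is at least $N/(6s^v)$. If $r=2$, fewer than half of the characters modulo $2^k$ have conductor less than $2^{k-2}$, so we can arrange conductor at least $N/(4s^v)$. Multiplying $\xi_0$ by a suitable primitive character modulo $s^v$ gives $\xi$.

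\smallskip
For the last assertion, let $P$ be the largest divisor of $q^n-1$ composed of primitive divisors. For $n\ge3$, the standard facts on values of cyclotomic polynomials give $P\ge\Phi_n(q)/n\gg q^{\varphi(n)}/n$. Every power of a primitive divisor is $1$ modulo $n$. So if the hypothesis fails for $a$, the component of $a$ in $\cX[P]$ is killed by $(n+1)(2n+1)$. This happens for a proportion $O(n^2/P)$ of $\cX[q^n-1]$, while the elements of degree $n$ form a proportion $\gg1$.
\end{proof}

\subsection{Other coefficients and other fields}

\begin{corollary}\label{cor:modl}
Fix $n$ and $q$. For all but finitely many primes $\ell$, the twisting rank for cuspidal $\overline\F_\ell$-representations of $G_n$, defined with the gamma factors $\widetilde\gamma$ of \cite{BGGIMZ}, equals $\tw(n,q)$.
\end{corollary}

\begin{proof}
Suppose that $\ell\nmid\#G_n$, and fix a place of $\overline\Q$ above $\ell$. For $m\le n$, reduction is a bijection on irreducible representations of $G_m$ that preserves cuspidality and genericity. Moreover, $\widetilde\gamma$ is the reduction of $\gamma$ \cite[\S1]{BGGIMZ}. The finitely many nonzero differences $\gamma(\pi_1\times\pi',\psi)-\gamma(\pi_2\times\pi',\psi)$ are algebraic, so they are units above all but finitely many $\ell$.
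\end{proof}

\begin{corollary}
Let $\mathcal F$ be a $p$-adic field with residue field $\F_q$. Among the unitarizable depth-zero supercuspidal representations of $\GL_n(\mathcal F)$ with a given central character, each is determined by its gamma factors against the depth-zero supercuspidal representations of $\GL_m(\mathcal F)$ with $m\le CL^{1/2}(\log L)^{3/2}$.
\end{corollary}

\begin{proof}
Such a representation is determined by its central character and a cuspidal representation of $G_n$. By \cite[Theorem~3.11]{NZ}, for $m<n$ and an additive character lifting $\psi$, its gamma factors equal the finite ones up to nonzero factors depending only on $n$ and the twist. By Theorem~\ref{thm:formula}, agreement for cuspidal twists implies agreement for generic twists, so Theorem~\ref{thm:main} applies.
\end{proof}

\appendix

\section{Counterexamples when \texorpdfstring{$q$}{q} is not prime}

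These examples realize alternative (i) of Proposition~\ref{prop:dichotomy}. The orbits involved are stable under all twists of small rank.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(1)]
For $M\ge2$, put
\[
n_0=\lcm(1,\dots,M),\quad N_0=q^{n_0}-1,\quad Q=\lcm_{m\le M}(q^m-1),\quad N=N_0Q .
\]
Then $Q\mid N_0$, and $4\mid N_0$ if $N_0$ is even. So the subgroup $1+N_0\Z$ of $(\Z/N)^\times$ is cyclic of order $Q$, generated by $1+N_0=q^{n_0}$. It follows that $a=1/N$ and $b=p/N$ have degree $n=n_0Q$, and that $O_a$ and $O_b$ are stable under translation by $\cX[Q]$. The two orbits are distinct, since $p$ has order $fn_0>n_0$ modulo $N_0$.

Let $t$ have degree $m\le M$. Then $m\mid n$ and $t\in\cX[Q]$, so
\[
G(a,t)=g_n(a)^m=g_n(pa)^m=G(b,t).
\]
The central character of $\pi_b$ is the $p$-th power of that of $\pi_a$, so the two agree at $-1$. Theorem~\ref{thm:formula} now gives $\tw(n,q)>M$. Finally, $n\le M!\,q^{M(M+1)/2}\le q^{M^2}$ for large $M$.
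\end{proof}

\section{Counterexamples over prime fields}

Here $q=p$, and the examples realize alternative (ii).

\subsection{Preliminaries}
We use the Hasse--Davenport product formula in a form that does not require $r\mid q^k-1$. It expresses the inductivity in degree zero of local constants for a totally and tamely ramified extension of degree $r$ \cite[\S\S4--5]{Del}.

\begin{theorem}[Hasse--Davenport, Langlands, Deligne]\label{thm:HD}
Let $r\ne p$ be a prime and $k\ge1$. There is $C_{r,k}\ne0$ such that, for all $y\in\cX[q^k-1]$,
\[
\prod_{x}g_{k\nu(x)}(x)=C_{r,k}\,\chi_{y,k}(r)^{-1}g_k(y).
\]
Here $x$ runs over representatives of the orbits of $q^k$ on $\{x\in\cX: rx=y\}$, and $\nu(x)$ is the size of the orbit of $x$.
\end{theorem}

We also need small primes with a given primitive root in an arithmetic progression. The proof is Hooley's argument \cite{Hoo}, with the dependence on the modulus made explicit; compare \cite{Zoe}.

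\begin{lemma}\label{lem:hooley}
Assume GRH. There is $C_p$ with the following property. For every sufficiently large $Q$ that is prime to $p$ and divisible by $p^2-1$, there is a prime $r\le Q^{C_p}$ such that $r\equiv p\pmod Q$ and $p$ is a primitive root modulo $r$.
\end{lemma}

\begin{proof}
Put $W=p^3Q$. By quadratic reciprocity there is $r_0\in(\Z/W)^\times$, with $r_0\equiv p\pmod Q$, such that $p$ is a quadratic non-residue of every prime in the class $r_0$. Let $s_0$ be the product of the odd primes dividing $p(p-1)$, and let $K=\Q(\zeta_W,p^{1/s_0})$. For odd squarefree $k$, the polynomial $X^k-p$ is irreducible over every abelian number field. So $K/\Q$ is Galois of degree $s_0\varphi(W)$. Let $\mathcal C$ be the conjugacy class of the automorphism
\[
\zeta_W\mapsto\zeta_W^{r_0},\qquad p^{1/s_0}\mapsto\zeta_{s_0}p^{1/s_0}.
\]
It has at most $s_0$ elements.

Let $x=W^J$, where $J\ge100$ will be chosen in terms of $p$. Let $\mathcal P$ be the set of primes $r\le x$ with Frobenius class $\mathcal C$. The conditional Chebotarev theorem \cite[Th\'eor\`eme~4]{Ser} gives
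\[
\#\mathcal P=H+O_p(\sqrt x\log x),\qquad H=\frac{\#\mathcal C\cdot\operatorname{Li}(x)}{s_0\varphi(W)}\gg_p\frac{x}{\varphi(W)\log x}.
\]
If $p$ is not a primitive root modulo $r\in\mathcal P$, then $r$ splits completely in $\Q(\zeta_s,p^{1/s})$ for some prime $s$. The choices of $r_0$ and $\mathcal C$ exclude $s\mid 2s_0$. For the other primes $s\mid W$ we have $r\equiv p\not\equiv1\pmod s$. So $s\nmid W$, and the compositum of this field with $K$ has degree $s(s-1)$ over $K$.

Put $y=\sqrt x/(W\log^3x)$. We count these primes $r$ in three ranges of $s$, as $Q\to\infty$.
\begin{itemize}
\item For $s\le y$, the same Chebotarev theorem bounds their number by
\[
\sum_{3\le s\le y}\Big(\frac H{s(s-1)}+O_p(\sqrt x\log x)\Big)\le\big(\tfrac12+o(1)\big)H .
\]
\item For $y<s\le x/y$, the Brun--Titchmarsh inequality modulo $sW$ bounds their number by $O_p\big(H\sum_{y<s\le x/y}1/s\big)=O_p(H/J)$.
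\item For $s>x/y$, the prime $r$ divides $\prod_{j<y}(p^j-1)$. There are $O_p(y^2)=o(H)$ such primes.
\end{itemize}
If $J$ is large enough, some prime of $\mathcal P$ remains.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(2)]
Fix an odd prime $e\nmid p(p-1)$, and let $a_0=(p-1)/(p^e-1)$. Then $a_0$ has degree $e$, its orbit has sum zero, and $-a_0\notin O_{a_0}$ because $e$ is odd. For large $M$, apply Lemma~\ref{lem:hooley} with $Q=e\cdot\lcm_{m\le M}(p^{em}-1)$. We obtain a prime $r>Q$ with $\log r\ll_pM^2$.

Since $r\equiv p\not\equiv1\pmod e$, the elements $a_\pm=\pm a_0+1/r$ have degree $n=e(r-1)$, and
\[
O_{a_\pm}=O_{\pm a_0}+\big(\cX[r]\setminus\{0\}\big).
\]
These orbits are distinct and have sum zero. So $\pi_{a_+}$ and $\pi_{a_-}$ are distinct cuspidal representations with trivial central character.

Let $t$ have degree $m\le M$, and put $k=\lcm(e,m)$. The orbits of $p$ on $O_{\pm a_0}\times O_t$ have size $k$ and are represented by $(\pm a_0,p^it)$ for $0\le i<\gcd(e,m)$. Put $y_i=\pm a_0+p^it$. The orbits on $O_{a_\pm}\times O_t$ lying above the $i$-th one correspond to the orbits of $p^k$ on $\{x: rx=ry_i\}\setminus\{y_i\}$. So Theorem~\ref{thm:HD} gives
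\[
G(a_\pm,t)=\prod_iC_{r,k}\,\chi_{ry_i,k}(r)^{-1}\,\frac{g_k(ry_i)}{g_k(y_i)} .
\]
We have $ry_i=py_i$, so each quotient of Gauss sums equals $1$. The character $\chi_{a_0,k}$ is trivial on $\F_p^\times$, so $\chi_{ry_i,k}(r)$ does not depend on the sign. Hence $G(a_+,t)=G(a_-,t)$. By Theorem~\ref{thm:formula}, the two representations have the same gamma factors in all ranks $m\le M$. Since $\log n\ll_pM^2$, and $n\to\infty$ with $M$, the theorem follows.
\end{proof}

\begin{thebibliography}{BGG$^+$25}

\bibitem[ADKT26]{ADKT} M. Adrian, J. Diamond, K. Kramer and G. K.-F. Tam, \emph{Distinguishing Gauss sums}, arXiv:2609.28211.

\bibitem[ALST18]{ALST} M. Adrian, B. Liu, S. Stevens and G. K.-F. Tam, \emph{On the sharpness of the bound for the local converse theorem of $p$-adic $\GL_{\mathrm{prime}}$}, Proc. Amer. Math. Soc. Ser. B \textbf{5} (2018).

\bibitem[BLSW96]{BLSW} E. Bach, R. Lukes, J. Shallit and H. C. Williams, \emph{Results and estimates on pseudopowers}, Math. Comp. \textbf{65} (1996).

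\bibitem[BGG$^+$25]{BGGIMZ} J. Bakeberg, M. Gerbelli-Gauthier, H. Goodson, A. Iyengar, G. Moss and R. Zhang, \emph{Mod $\ell$ gamma factors and a converse theorem for finite general linear groups}, arXiv:2307.07593.

\bibitem[BS02]{BS} F. Beukers and C. J. Smyth, \emph{Cyclotomic points on curves}, Number Theory for the Millennium I, A K Peters, 2002.

\bibitem[Cha19]{Chai} J. Chai, \emph{Bessel functions and local converse conjecture of Jacquet}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[Del73]{Del} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Modular Functions of One Variable II, Lecture Notes in Math. 349, Springer, 1973.

\bibitem[Gre55]{Gre} J. A. Green, \emph{The characters of the finite general linear groups}, Trans. Amer. Math. Soc. \textbf{80} (1955).

\bibitem[Hoo67]{Hoo} C. Hooley, \emph{On Artin's conjecture}, J. Reine Angew. Math. \textbf{225} (1967).

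\bibitem[JL18]{JL} H. Jacquet and B. Liu, \emph{On the local converse theorem for $p$-adic $\GL_n$}, Amer. J. Math. \textbf{140} (2018).

\bibitem[KR78]{KR} N. Koblitz and D. Rohrlich, \emph{Simple factors in the Jacobian of a Fermat curve}, Canad. J. Math. \textbf{30} (1978).

\bibitem[Lau94]{Lau} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. \textbf{66} (1994).

\bibitem[Nie14]{Nien} C. Nien, \emph{A proof of the finite field analogue of Jacquet's conjecture}, Amer. J. Math. \textbf{136} (2014).

\bibitem[NZ18]{NZ} C. Nien and L. Zhang, \emph{Converse theorem meets Gauss sums}, with an appendix by Z. Yun, arXiv:1806.04850.

\bibitem[Rod10]{Rod} E.-A. Roditty, \emph{On gamma factors and Bessel functions for representations of general linear groups over finite fields}, M.Sc. thesis, Tel Aviv University, 2010.

\bibitem[Sch60]{Sch} A. Schinzel, \emph{On the congruence $a^x\equiv b\pmod p$}, Bull. Acad. Polon. Sci. \textbf{8} (1960).

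\bibitem[Ser81]{Ser} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981).

\bibitem[SZ23]{SZ} D. Soudry and E. Zelingher, \emph{On gamma factors for representations of finite general linear groups}, arXiv:2301.04964.

\bibitem[Was97]{Was} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Springer, 1997.

\bibitem[Yam66]{Yam} K. Yamamoto, \emph{On a conjecture of Hasse concerning multiplicative relations of Gaussian sums}, J. Combin. Theory \textbf{1} (1966).

\bibitem[YZ21]{YZ} R. Ye and E. Zelingher, \emph{Epsilon factors of representations of finite general linear groups}, J. Number Theory \textbf{221} (2021); arXiv:1903.10413.

\bibitem[Zoe18]{Zoe} M. Zoeteman, \emph{Uniformly counting primes with a given primitive root and in an arithmetic progression}, arXiv:1810.04942.

\end{thebibliography}

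\end{document}
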